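\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\bbox}{\hfill$\Box$\medskip}

\begin{document}
\title{\bf\Large Gaussian Fluctuations in Convex Regularised Regression:\\ a Steiner Formula for the Lasso}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In high-dimensional regression with a Gaussian design, a least squares estimator with a convex penalty behaves, to first order, like a proximal map applied to a Gaussian vector. This description is known as state evolution. We determine the size of the error in this description and, under a stability condition, its law. The starting point is an exact formula for the distribution of the estimator, valid for every sample size, dimension and convex penalty. It is a mixture of Steiner type, indexed by a random number of degrees of freedom. We deduce that state evolution holds at the optimal rate $n^{-1/2}$, without smoothness, strong convexity or separability. Under the stability condition, the whole effective noise vector is asymptotically Gaussian in total variation. For the Lasso we obtain asymptotic normality of the debiased estimator in every direction and, for isotropic designs, a joint central limit theorem for the squared error, the model size and the number of false discoveries.
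\end{abstract}

\section{Introduction}

\subsection{Overview}

Consider a linear model with $n$ observations and $p$ Gaussian covariates, where $p$ is at most a multiple of $n$. The first order behaviour of the Lasso, and of other convex regularised estimators, is well understood in this regime. Laws of large numbers were proved by Bayati and Montanari \cite{BM}, using approximate message passing, and by Stojnic \cite{St} and Thrampoulidis, Oymak and Hassibi \cite{TOH}, using Gordon's inequality \cite{Go}. They show that the estimator resembles a proximal map evaluated at a Gaussian vector, with two parameters fixed by the {\it state evolution} equations.

\medskip

The corresponding second order problem has remained open: {\it how large are the deviations from state evolution, and what is their law?} Gordon's inequality compares optimal values, and a square root is lost in passing to minimisers. The bounds of Miolane and Montanari \cite{MM}, and those of Celentano, Montanari and Wei \cite{CMW} for correlated designs, accordingly reach the scale $n^{-1/4}$. Li and Wei \cite{LW} obtained $n^{-1/3}$, up to logarithms, for the isotropic Lasso. We know of no central limit theorem (CLT) for the squared error or the model size of the Lasso in this regime.

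\medskip

We approach the problem through an idea of Goldstein, Nourdin and Peccati \cite{GNP}. To prove a CLT for conic intrinsic volumes, they start from the Master Steiner formula of McCoy and Tropp \cite{MT}. This is an {\it exact} mixture identity that links the quantity of interest, a random number of degrees of freedom, to the projection of a Gaussian vector. They then apply Stein's method and Poincar\'e inequalities to the projection, using little more than its Lipschitz property. Here we prove a mixture identity of the same kind for regression, in which a proximal map replaces the projection, and we analyse it by similar means.

\subsection{Elements of convex regularisation}

\noindent\underline{\it The regression problem.} We observe $y=A\beta_0+\varepsilon$. The $n$ rows of $A$ are independent ${\cal N}(0,\Sigma)$ vectors in $\R^p$, with $\Sigma$ invertible, and $\varepsilon\sim{\cal N}(0,I_n)$ is independent of $A$. Other noise levels are obtained by scaling. The estimator $\hat\beta$ minimises $\frac12\|y-A\beta\|^2+{\rm pen}(\beta)$, where the penalty is proper, lower semicontinuous and convex. Put
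\[
X=A\Sigma^{-1/2},\qquad F(w)={\rm pen}(\beta_0+\Sigma^{-1/2}w).
\]
Then $X$ has independent standard Gaussian entries, and $\hat w=\Sigma^{1/2}(\hat\beta-\beta_0)$ minimises
\begin{equation}\label{e:ls}
\tfrac12\|\varepsilon-Xw\|^2+F(w).
\end{equation}
All minimisers have the same residual $\hat r=\varepsilon-X\hat w$. We write $\cal E$ for the event that a minimiser exists and $\hat r\neq0$.

\medskip

\noindent\underline{\it Proximal maps and random faces.} For $\theta=(R,z)\in(0,\infty)^2$ and $g\in\R^p$, set
\[
w_\theta(g)=\mathop{\rm argmin}_w\Big\{F(w)+\frac z2\|w\|^2-R\ip gw\Big\}.
\]
The map $(z/R)w_\theta$ is the 1-Lipschitz gradient of a convex function. Its Jacobian $J_\theta$ therefore exists almost everywhere, and is symmetric with spectrum in $[0,1]$. Writing $w=w_\theta(g)$, we define the following functions of $(g,\theta)$:
\begin{equation}\label{e:defs}
h=g-\frac zRw,\quad t=\sqrt{1+\|w\|^2},\quad \chi=\frac{zt}R,\quad s=\chi^2,\quad Z=\ip gw+R-\chi t .
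\end{equation}
The point $w$ is characterised by the relation $Rh\in\partial F(w)$.

Choose an orthonormal eigenbasis of $J_\theta$, and retain each vector independently with probability equal to its eigenvalue. Let $L$ be the span of the retained vectors and $K=\dim L$. We write $w_L,h_L$ for the projections of $w,h$ onto $L$, and $E_L$ for expectation over $L$. If $F$ is the convex indicator of a polyhedral cone, then $K$ is the dimension of the face containing the projection of $g$ in its relative interior. For Gaussian $g$, this is the random variable studied in \cite{GNP}.

Throughout, $\gamma$ is the standard Gaussian measure on $\R^p$, $\varphi_v$ is the ${\cal N}(0,v)$ density, $\varphi=\varphi_1$, and $\pi_z(j)=e^{-z}z^j/j!$, with $\pi_z(j)=0$ for $j<0$. Expectations of functions of $g$ are taken under $\gamma$.

\medskip

\noindent\underline{\it State evolution.} A star denotes evaluation at a distinguished parameter $\theta_*=(R_*,z_*)$, and $\tau_*=\sqrt nR_*/z_*$. Our basic assumption is that the state evolution equations have a non-degenerate solution.
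\begin{itemize}
\item[(A)] One has $p\le Mn$, $\tau_*\le M$, $z_*\ge n/M$, and
\[
\tau_*^2=1+E\|w_*\|^2,\qquad z_*=n-E\tr J_* .
\]
\end{itemize}
Under (A), $R_*$ is of order $\sqrt n$ and $z_*$ is of order $n$. The letters $c,C$ denote positive constants depending only on $M$. In asymptotic statements $n\to\infty$, $M$ is fixed, and all other data may vary with $n$. Put
\[
\Theta_x=\{\theta:\ |R-R_*|\le x,\ |z-z_*|\le x\sqrt n\}.
\]
Our limit theorems also use the following stability condition, in which $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm.
\begin{itemize}
\item[(B)] For each fixed $x$, one has $\sup_{\theta\in\Theta_x}E\|J_\theta-J_*\|_{HS}^2=o(n)$.
\end{itemize}

\noindent\underline{\it The effective noise.} Let $\hat s=\hat\chi^2$ be a chi-squared variable with $n+1$ degrees of freedom, independent of the data. On $\cal E$, define
\begin{equation}\label{e:hats}
\hat R=\|\hat r\|,\qquad \hat z=\frac{\hat R\,\hat\chi}{\sqrt{1+\|\hat w\|^2}},\qquad \hat g=\frac{X^T\hat r+\hat z\hat w}{\hat R},
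\end{equation}
and $\hat\theta=(\hat R,\hat z)$. Off $\cal E$, these variables are given arbitrary values. The optimality condition $X^T\hat r\in\partial F(\hat w)$ says exactly that
\[
\hat w=w_{\hat\theta}(\hat g).
\]
The value of $s$ at $(\hat g,\hat\theta)$ is $\hat s$, and we denote the value of $Z$ there by $\hat Z$.

\subsection{Main theoretical contributions}

Our first result requires neither (A) nor (B). For $m\in\R$, set
\[
Q_L(m)=(t^2-\|w_L\|^2)(m+\|h_L\|^2)+\ip{w_L}{h_L}^2 .
\]

\begin{theorem}[Exact law]\label{t:exact}
Let $n,p\ge1$, and let $F$ be proper, lower semicontinuous and convex. Almost surely on $\cal E$, the minimiser of \eqref{e:ls} is unique. Restricted to $\cal E$, the law of $(\hat g,\hat R,\hat z)$ has density
\begin{equation}\label{e:master}
\frac2{R^2}\,\varphi(Z)\,E_L\big[\pi_z(n-K)\,Q_L(n-K)\big]
\end{equation}
with respect to $\gamma(dg)\,dR\,dz$.
\end{theorem}

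To state the second order theory, introduce
\[
\Delta_\theta=\tr J_\theta-\frac zR\ip g{w_\theta},\qquad v_\theta=z+\tr(J_\theta-J_\theta^2),
\]
and define the random variable $\hat N$ by
\begin{equation}\label{e:N}
\hat s=n-\Delta_*(\hat g)-\frac{\sqrt n}{\tau_*}\hat Z-\sqrt{v_*(\hat g)}\,\hat N .
\end{equation}

\begin{theorem}\label{t:main}
Assume {\rm (A)}.
\begin{enumerate}
\item[\rm 1.] Let $1\le x\le c\sqrt n$. With probability at least $1-Ce^{-cx^2}$, the event $\cal E$ occurs and
\begin{equation}\label{e:rate}
|\hat R-R_*|+\frac{|\hat z-z_*|}{\sqrt n}+\sqrt n\,\|\hat w-w_*(\hat g)\|\le Cx .
\end{equation}
For every Borel set ${\cal B}\subset\R^p$ and every 1-Lipschitz $f:\R^p\to\R$,
\begin{gather}
P(\hat g\in{\cal B})\le Cx\,\gamma({\cal B})+Ce^{-cx^2},\label{e:dom}\\
P\Big(|f(\hat w)-Ef(w_*)|>\frac{Cx}{\sqrt n}\Big)\le Ce^{-cx^2}.\label{e:lip}
\end{gather}
\item[\rm 2.] If {\rm (B)} also holds, then
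\begin{equation}\label{e:tv}
d_{TV}\big((\hat g,\hat Z,\hat N),\ {\cal N}(0,I_{p+2})\big)\longrightarrow0,
\end{equation}
and
\begin{equation}\label{e:df}
n-\hat z-\tr J_{\hat\theta}(\hat g)=\sqrt{v_*(\hat g)}\,\hat N+o_P(\sqrt n).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}{\rm
Lemma \ref{l:jac} below shows that $\hat w$ is the unique minimiser of
\begin{equation}\label{e:gordon}
\tfrac12\Big(\sqrt s\sqrt{1+\|w\|^2}-\ip gw+Z\Big)_+^2+F(w)
\end{equation}
for $(g,s,Z)=(\hat g,\hat s,\hat Z)$. The auxiliary problem of \cite{St,TOH} is \eqref{e:gordon} with $Z=0$ and with $s\sim\chi^2_n$ independent of $g$. Part 2 identifies a correction, namely \eqref{e:N}, under which this problem reproduces the estimator in total variation.

The correction matters even for $F=0$ and $p/n\to\kappa\in(0,1)$. In that case the minimiser satisfies $\|w\|^2=\|g\|^2/(s-\|g\|^2)$. Under \eqref{e:N} the denominator is asymptotically ${\cal N}(n-p,2(n-p))$ and independent of $g$, in agreement with the classical law $\chi^2_p/\chi^2_{n-p+1}$ of the least squares error. An independent $s$ gives the wrong variance. The same example shows that the rate in \eqref{e:lip} cannot be improved.}
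\end{remark}

\begin{remark}{\rm
Let $F$ be the convex indicator of a polyhedral cone. Then $K$ depends only on $g$, $Q_L(m)=m$ and $Z=R-z/R$, and the integral of \eqref{e:master} over $\theta$ is ${\bf 1}_{\{K<n\}}$. Thus $\hat g$ is exactly Gaussian on $\{K<n\}$, and $P({\cal E})$ is the sum of the conic intrinsic volumes of index less than $n$. The latter is a familiar identity of conic integral geometry.}
\end{remark}

\subsection{Applications to the Lasso}

\subsubsection{General framework}

In this subsection ${\rm pen}(\beta)=\lambda\sqrt n\|\beta\|_1$, and $\hat k$ is the number of nonzero coordinates of $\hat\beta$. We assume the following.
\begin{itemize}
\item[(L)] One has $p\le Mn$ and $\|\beta_0\|_1\le M\sqrt n$. Moreover, $\lambda$ and the eigenvalues of $\Sigma$ lie in $[1/M,M]$.
\end{itemize}
No sparsity is required. The next statement is proved in the Appendix.

\begin{proposition}\label{p:lasso}
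Condition {\rm (L)} implies {\rm (A)}, with a larger $M$, and {\rm (B)}. Moreover $v_*=z_*$, and $\tr J_{\hat\theta}(\hat g)=\hat k$ almost surely on $\cal E$.
\end{proposition}

\subsubsection{Debiasing in every direction}

Following \cite{JM}, define $\hat\beta^d=\hat\beta+\Sigma^{-1}A^T\hat r/(n-\hat k)$. Bellec and Zhang \cite{BZ23} proved that linear functionals of $\hat\beta^d$ are asymptotically normal for most directions, and found that the usual variance can require an additional term. The guarantees for $\hat\beta^d$ in \cite{CMW} hold on average over the coordinates. The next result has no exceptional directions.

\begin{theorem}\label{t:debias}
Assume {\rm (L)}. Let $a=a_n$ be any deterministic vectors with $\|\Sigma^{-1/2}a\|=1$, and put $\rho^2=1+z_*R_*^{-2}\ip{\Sigma^{-1/2}a}{Ew_*}^2$. Then
\[
\frac{n-\hat k}{\rho\,\|y-A\hat\beta\|}\,\ip a{\hat\beta^d-\beta_0}\ \stackrel{\rm Law}{\longrightarrow}\ {\cal N}(0,1).
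\]
\end{theorem}

\pf By \eqref{e:hats}, \eqref{e:rate} and \eqref{e:df},
\[
\frac{n-\hat k}{\hat R}\,\Sigma^{1/2}(\hat\beta^d-\beta_0)=\hat g+\frac{n-\hat k-\hat z}{\hat R}\,\hat w=\hat g+\frac{\sqrt{z_*}}{R_*}\hat N\,w_*(\hat g)+o_P(1),
\]
where the error is measured in Euclidean norm. By \eqref{e:tv}, we may replace $(\hat g,\hat N)$ with a standard Gaussian vector. The Poincar\'e inequality bounds the variance of $\ip{\Sigma^{-1/2}a}{w_*}$ by $\tau_*^2/n$, so this variable may be replaced with its mean. \bbox

\subsubsection{Squared error, model size and false discoveries}

Let $\Sigma=I_p$ and $b_i=\sqrt n\beta_{0,i}$, and use the coordinates $\vartheta=(\tau,\zeta)=(\sqrt nR/z,\ z/n)$ in place of $\theta$. With ${\rm soft}(u,\alpha)={\rm sign}(u)(|u|-\alpha)_+$, put
\[
e_i={\rm soft}(b_i+\tau g_i,\lambda/\zeta)-b_i,\qquad a_i={\bf 1}_{\{|b_i+\tau g_i|>\lambda/\zeta\}}.
\]
Then $\sqrt n\,w_\theta=(e_i)_i$ and $\tr J_\theta=\sum_ia_i$. State evolution reads $m(\vartheta_*)=0$, where
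\[
m(\vartheta)=\Big(\tau^2-1-\frac1n\sum_iEe_i^2,\ \ \zeta-1+\frac1n\sum_iEa_i\Big).
\]
Let $H$ be the Jacobian matrix of $m$ at $\vartheta_*$. Fix real numbers $\alpha_1,\alpha_2,\alpha_3$, and set
\begin{align*}
\hat T&=\alpha_1n\|\hat\beta-\beta_0\|^2+\alpha_2\hat k+\alpha_3\#\{i:\hat\beta_i\ne0=\beta_{0,i}\},\\
\psi_i&=\alpha_1e_i^2+\alpha_2a_i+\alpha_3a_i{\bf 1}_{\{b_i=0\}},\qquad \mu(\vartheta)=\frac1n\sum_iE\psi_i .
\end{align*}
A superscript $\circ$ means that a variable is evaluated at $\vartheta_*$ and centered. For a standard Gaussian vector $(g,N_1,N_2)$, define
\begin{align*}
U_1&=\frac1{\sqrt n}\sum_i(e_i^2-\tau g_ie_i+\tau^2a_i)^\circ+\tau_*N_1+\tau_*^2\sqrt{\zeta_*}\,N_2,\\
U_2&=-\frac1{\sqrt n}\sum_ia_i^\circ-\sqrt{\zeta_*}\,N_2 .
\end{align*}

\begin{theorem}\label{t:clt}
Assume {\rm (L)} and $\Sigma=I_p$. For large $n$ the matrix $H$ is invertible, and
\[
\varsigma^2:={\rm Var}\Big(\frac1{\sqrt n}\sum_i\psi_i^\circ+\ip{\nabla\mu(\vartheta_*)}{H^{-1}U}\Big)
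\]
is bounded. The Prokhorov distance between the law of $(\hat T-n\mu(\vartheta_*))/\sqrt n$ and ${\cal N}(0,\varsigma^2)$ tends to zero. If $\liminf n^{-1}\sum_i{\rm Var}(\psi_i^\circ)>0$, then $\liminf\varsigma>0$.
\end{theorem}

Since the $\alpha_j$ are arbitrary, this is a joint CLT for the three statistics. When $p\ge n/M$, at least half of the $b_i$ are bounded by a constant, so the last condition holds for the squared error and for the model size.

\medskip

\pf We have $|e_i|\le\tau|g_i|+\lambda/\zeta$. Near $\vartheta_*$, the functions $Ee_i^2$ and $Ea_i$ have first and second derivatives bounded uniformly in $b_i$, and $E|\psi_i(\vartheta)-\psi_i(\vartheta_*)|^2\le C'\|\vartheta-\vartheta_*\|$, with $C'$ depending on $M$ and the $\alpha_j$. Independence of the coordinates, Chebyshev's inequality and Lemma \ref{l:transfer} below give
\begin{equation}\label{e:expand}
\hat T=\sum_i\psi_i(\hat\vartheta,\hat g_i)=n\mu(\hat\vartheta)+\sum_i\psi_i^\circ(\hat g_i)+o_P(\sqrt n).
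\end{equation}
The same expansion applies in particular to $\sum e_i^2$ and $\sum a_i$.

By \eqref{e:hats}, we have $\hat\tau^2-1-\|\hat w\|^2=\hat\tau^2(n-\hat s)/n$. Insert \eqref{e:N}, in which $\Delta_*=\sum_i(a_i-g_ie_i/\tau)^\circ$. This gives the first coordinate of
\[
\sqrt n\,m(\hat\vartheta)=\hat U+o_P(1),\qquad\hat U:=U(\hat g,\hat Z,\hat N),
\]
and \eqref{e:df} gives the second. By \eqref{e:rate}, the sequence $\sqrt n(\hat\vartheta-\vartheta_*)$ is tight. Hence
\begin{equation}\label{e:lin}
H\sqrt n(\hat\vartheta-\vartheta_*)=\hat U+o_P(1).
\end{equation}
By \eqref{e:tv}, we may treat $(\hat g,\hat Z,\hat N)$ as $(g,N_1,N_2)$.

The matrices $H$ are bounded. If a subsequence had a singular limit, \eqref{e:lin} would give a unit vector $\ell$ with $\ip\ell U\to0$ in probability along it. This is impossible, because the part of $U$ involving $(N_1,N_2)$ is uniformly non-degenerate and independent of the rest. So $H^{-1}$ is eventually bounded. The normal approximation now follows from \eqref{e:expand}, \eqref{e:lin} and Lyapunov's CLT.

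Finally, suppose that $\varsigma\to0$ along a subsequence. The coefficients of $N_1$ and $N_2$ force $\nabla\mu(\vartheta_*)\to0$, and then $n^{-1}\sum_i{\rm Var}(\psi_i^\circ)\to0$. \bbox

\subsection{Connections with earlier work}

The proof of Theorem \ref{t:exact} begins with a Kac--Rice computation. Such computations have been applied to least squares on the sphere \cite{FT} and, at the exponential scale, to empirical risk minimisation \cite{AMS}. Zhou \cite{Zh} used a related change of variables for the Lasso with a fixed design. Amelunxen and B\"urgisser \cite{AB} expressed the solution probabilities of Gaussian conic programs through curvature measures. What we add is the auxiliary variable $\hat\chi$, which turns the Kac--Rice density into a mixture of Gaussian measures, and the observation that the prefactor matches the Jacobian of Gordon's problem.

Sharper estimates than those quoted in the Overview are available in special settings. These include smooth strongly convex problems \cite{EK}, minimum norm least squares \cite{LXW}, and a fixed number of iterations of a first order method \cite{Re}. For recent work on CLTs for conic intrinsic volumes themselves, see \cite{Ka}.

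Our arguments use the quadratic loss, and the Gaussian law of both design and noise. We make no claim outside this setting.

\subsection{Plan}

Section 2 proves the exact formula. Sections 3 and 4 prove Parts 1 and 2 of Theorem \ref{t:main}, respectively. The Appendix lists the standard estimates that we use and proves Proposition \ref{p:lasso}.

\section{A Steiner formula for regularised least squares}

\subsection{The exact law}

\noindent{\em Proof of Theorem \ref{t:exact}:} Fix $z>0$. The map $(w,\xi)\mapsto u=\xi+zw$ is a bijection from the graph of $\partial F$ onto $\R^p$. Its inverse $u\mapsto(w(u),\xi(u))$ is Lipschitz, with $\nabla w=J/z$ and $\nabla\xi=I-J$ almost everywhere. When $u=Rg$, we have $w(u)=w_\theta(g)$, $J=J_\theta(g)$ and $\xi(u)=Rh$.

\smallskip

\noindent{\it Step 1: change of variables.} Let $(x^T,\varepsilon_1)$ be the first row of $(X,\varepsilon)$, and fix the remaining rows $(X',\varepsilon')$. For $u\in\R^p$ and $r_1\ne0$, define ${\cal T}(u,r_1)=(x,\varepsilon_1)$ by
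\[
x=\frac{\xi(u)-X'^T(\varepsilon'-X'w(u))}{r_1},\qquad \varepsilon_1=r_1+\ip x{w(u)}.
\]
These equations are the optimality conditions for \eqref{e:ls}. The fibre of $\cal T$ over $(x,\varepsilon_1)$ therefore corresponds to the minimisers whose residual has nonzero first coordinate. Since $\cal T$ is locally Lipschitz, almost every fibre is countable, by the area formula \cite{EG}. The minimisers form a convex set and share their residual, so almost every fibre has at most one point. By rotation invariance in $\R^n$, we have $\hat r_1\neq0$ almost surely on $\cal E$. This proves uniqueness.

Subtracting $w^T$ times the first $p$ rows of the Jacobian matrix from its last row, we find
\[
\det\nabla{\cal T}=\det\begin{pmatrix}(I-J+X'^TX'J/z)/r_1&-x/r_1\\ x^TJ/z&1\end{pmatrix}=r_1^{-p}D,
\]
where $D=\det(I-J+X^TXJ/z)$. Expanding by columns in an eigenbasis of $J$ gives
\begin{equation}\label{e:steiner}
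D=E_L\big[z^{-K}\det(X^TX)_L\big]\ge0,
\end{equation}
where the subscript denotes compression to $L$.

Apply the area formula, integrate over $(X',\varepsilon')$, and substitute $r'=\varepsilon'-X'w(u)$. Write $r=(r_1,r')$ and $R=\|r\|$. For fixed $(u,r)$, the matrix $X'$ parametrises the affine space $\{X:X^Tr=\xi\}$. On this space $|r_1|^{-p}dX'=R^{-p}dX$, where $dX$ is its Euclidean volume. Thus, for measurable $\Psi\ge0$ and $\hat u=X^T\hat r+z\hat w$,
\[
E[{\bf 1}_{\cal E}\Psi(\hat u,\hat R)]=\int\!\!\int\frac{\Psi(u,R)}{R^p}\int_{X^Tr=\xi}D\,\frac{e^{-\frac12\|X\|_{HS}^2-\frac12\|r+Xw\|^2}}{(2\pi)^{n(p+1)/2}}\,dX\,dr\,du .
\]

\noindent{\it Step 2: integration over the design.} Put $h=\xi/R$ and write $X=R^{-1}rh^T+OY$. Here the columns of $O$ form an orthonormal basis of $r^\perp$, and $Y\in\R^{(n-1)\times p}$. Then $X^TX=hh^T+Y^TY$, and
\[
\|X\|_{HS}^2+\|r+Xw\|^2=\|h\|^2+(R+\ip hw)^2+\|Y\|_{HS}^2+\|Yw\|^2 .
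\]
The weight $(2\pi)^{-(n-1)p/2}e^{-(\|Y\|_{HS}^2+\|Yw\|^2)/2}$ has mass $t^{1-n}$. After normalisation it makes the rows of $Y$ independent and Gaussian, with covariance $\Omega=I-ww^T/t^2$.

For a standard Gaussian $(n-1)\times k$ matrix $G$, one has $E\det G^TG=(n-1)(n-2)\cdots(n-k)$. Whiten the rows of $Y$ on $L$, and rotate $\Omega_L^{-1/2}h_L$ onto a coordinate axis. For $K\le n$, this gives
\begin{align*}
E_Y\det(hh^T+Y^TY)_L&=\frac{(n-1)!}{(n-K)!}\det\Omega_L\,\big(n-K+\ip{h_L}{\Omega_L^{-1}h_L}\big)\\
&=\frac{(n-1)!}{(n-K)!}\,\frac{Q_L(n-K)}{t^2}.
\end{align*}
The second equality uses $\det\Omega_L=1-\|w_L\|^2/t^2$ and $\Omega_L^{-1}=I+w_Lw_L^T/(t^2-\|w_L\|^2)$. For $K>n$ the determinant vanishes, and we read $1/(n-K)!$ as zero.

Put $c_n=2^{1-n/2}/\Gamma(n/2)$. Polar coordinates in $r$ show that, on $\cal E$, the pair $(\hat u,\hat R)$ has density
\begin{equation}\label{e:uR}
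\frac{c_n(n-1)!\,R^{n-1}}{t^{n+1}(2\pi R^2)^{p/2}}\,e^{-\frac12\|h\|^2-\frac12(R+\ip hw)^2}\,E_L\Big[\frac{z^{-K}Q_L(n-K)}{(n-K)!}\Big].
\end{equation}
By \eqref{e:steiner}, this expression does not depend on the choice of eigenbasis.

\smallskip

\noindent{\it Step 3: mixing over $z$.} Given the data, the density of $\hat z$ at $z$ is
\[
c_{n+1}(t/R)^{n+1}z^ne^{-z^2t^2/(2R^2)}.
\]
Include this factor in $\Psi$, use \eqref{e:uR} with the same $z$, integrate over $z$, and substitute $u=Rg$. The duplication formula gives $c_nc_{n+1}(n-1)!=\sqrt{2/\pi}$. Since $g=h+(z/R)w$ and $Z=\ip hw+R-z/R$, we also have
\[
\|h\|^2+(R+\ip hw)^2+\frac{z^2t^2}{R^2}=\|g\|^2+Z^2+2z .
\]
Collecting the factors yields \eqref{e:master}. \bbox

\subsection{The formula in Gordon's coordinates}

The diagonal terms cancel in $\|w_L\|^2\|h_L\|^2-\ip{w_L}{h_L}^2$. By independence of the retained directions, it follows that
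\begin{equation}\label{e:Q}
Q:=E_LQ_L(z)=(t^2-\ip w{Jw})(z+\ip h{Jh})+\ip w{Jh}^2\ \ge z .
\end{equation}

\begin{lemma}\label{l:jac}
For all $(g,\theta)$, the point $w_\theta(g)$ is the unique minimiser of \eqref{e:gordon}, with $s$ and $Z$ given by \eqref{e:defs}. For fixed $g$, the map $\theta\mapsto(s,Z)$ is injective and locally Lipschitz. For almost every $(g,\theta)$, its Jacobian has absolute value $2Q/R^2$.
\end{lemma}

\pf At $w=w_\theta(g)$, the bracket in \eqref{e:gordon} equals $R>0$, and the gradient of the first term is $-Rh$. Since $Rh\in\partial F(w)$, this point minimises the convex function \eqref{e:gordon}. That function is strictly convex near $w$, so the minimiser is unique. Thus $(g,s,Z)$ determines $w$, then $R$, and then $z=R\chi/t$.

For $\theta'=(R',z')$, the characterisation of the proximal point gives
\[
w_{\theta'}(g)=w_\theta\Big(\frac{R'g-(z'-z)w_{\theta'}(g)}R\Big).
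\]
Consequently
\begin{equation}\label{e:liptheta}
z\|w_{\theta'}-w_\theta\|\le|R'-R|\,\|g\|+|z'-z|\,\|w_{\theta'}\|,
\end{equation}
which gives local Lipschitz continuity. The same identity shows that $dw=J(g\,dR-w\,dz)/z$ wherever $J_\theta(g)$ exists.

Put $\omega_1=dR/R$ and $\omega_2=dz/z-dR/R$, so that $dw=(R/z)Jh\,\omega_1-Jw\,\omega_2$. Then
\begin{align*}
t^2\,d\log\chi&=(R/z)\ip w{Jh}\,\omega_1+(t^2-\ip w{Jw})\,\omega_2,\\
dZ+t\,d\chi&=dR+\ip h{dw}=(R/z)(z+\ip h{Jh})\,\omega_1-\ip w{Jh}\,\omega_2 .
\end{align*}
The wedge product of these forms is $t^2\,d\log\chi\wedge dZ=z^{-2}Q\,dz\wedge dR$. It remains to use $ds=2z^2t^2R^{-2}\,d\log\chi$. \bbox

\begin{corollary}\label{c:gordon}
On $\cal E$, the triple $(\hat g,\hat s,\hat Z)$ has density $\varphi(Z)\Lambda$ with respect to $\gamma(dg)\,ds\,dZ$. Here $\Lambda=0$ off the image of the map in Lemma \ref{l:jac}, while on the image
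\[
\Lambda=\frac{E_L[\pi_z(n-K)Q_L(n-K)]}{Q}\le\min(1,z^{-1/2}).
\]
\end{corollary}

\pf The formula follows from Theorem \ref{t:exact} and Lemma \ref{l:jac}. Since $j\pi_z(j)=z\pi_z(j-1)$, we have
\begin{multline}\label{e:split}
\pi_z(n-K)Q_L(n-K)=\pi_z(n-1-K)\,z\,(t^2-\|w_L\|^2)\\
+\pi_z(n-K)\big[(t^2-\|w_L\|^2)\|h_L\|^2+\ip{w_L}{h_L}^2\big].
\end{multline}
The coefficients of the two Poisson probabilities are nonnegative and sum to $Q_L(z)$. Hence $\Lambda\le\max_j\pi_z(j)$, and \eqref{e:llt} applies. \bbox

\section{Concentration bounds at the optimal rate}

We assume (A) from now on. Corollary \ref{c:gordon} reduces Part 1 of Theorem \ref{t:main} to two facts about the proximal map, one probabilistic and one deterministic. For $1\le x\le\sqrt n$, let
\[
B_x=\{g:\ \|g\|\le C_1\sqrt n,\ |\chi_*-\sqrt n|\le C_1x,\ |Z_*|\le C_1x\}.
\]

\begin{lemma}\label{l:conc}
For a suitable $C_1=C_1(M)$, one has $\gamma(B_x^c)\le Ce^{-x^2}$.
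\end{lemma}

\pf The map $w_*$ is $\tau_*/\sqrt n$-Lipschitz. Hence $\chi_*=\sqrt n\,t_*/\tau_*$ is 1-Lipschitz, and $E\chi_*^2=n$. Gaussian concentration handles $\chi_*$ and $\|g\|$.

By Stein's identity and (A),
\[
E\ip g{w_*}=\frac{\tau_*}{\sqrt n}E\tr J_*=\sqrt n\,\tau_*-R_* .
\]
Therefore $Z_*=\ip g{w_*}+R_*-\sqrt n\,t_*^2/\tau_*$ is centered. Also,
\[
\|\nabla Z_*\|\le3\|w_*\|+\tau_*\|g\|/\sqrt n\le C(1+\|g\|/\sqrt n).
\]
Apply \eqref{e:poinc} with $q=2x^2$, followed by Markov's inequality. \bbox

Define
\[
G_x=\{(g,\theta):\ g\in B_x,\ |\chi-\sqrt n|\le x,\ |Z|\le x\}.
\]

\begin{lemma}\label{l:stab}
There is $c_0=c_0(M)>0$ such that, if $1\le x\le c_0\sqrt n$ and $(g,\theta)\in G_x$, then
\[
|R-R_*|+\frac{|z-z_*|}{\sqrt n}+\sqrt n\,\|w_\theta-w_*\|\le Cx .
\]
Moreover, $R\ge R_*/2$, $z\ge z_*/2$, $t\le C$, $\|h\|\le C\sqrt n$ and $Q\le Cn$.
\end{lemma}

\pf Write $w=w_\theta(g)$, $\delta=\|w-w_*\|$ and $\eta=tt_*-1-\ip w{w_*}$. Since $t^2t_*^2-(1+\ip w{w_*})^2\ge\delta^2$, we have $\eta\ge\delta^2/(2tt_*)$. Monotonicity of $\partial F$ gives
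\[
(R-R_*)\ip g{w-w_*}\ge\ip{zw-z_*w_*}{w-w_*}=(zt-z_*t_*)(t-t_*)+(z+z_*)\eta .
\]
Substitute $\ip gw=Z+\chi t-R$ and $zt=R\chi$, together with their starred versions. After cancellation,
\[
(R-R_*)^2+(z+z_*)\eta\le(R-R_*)(Z-Z_*)+(\chi-\chi_*)(Rt_*-R_*t).
\]
On $B_x$ we have $t_*\le C$, and always $|t-t_*|\le\delta$. It follows that
\begin{equation}\label{e:coerc}
(R-R_*)^2+\frac{cn\delta^2}{1+\delta}\le Cx\big(|R-R_*|+\sqrt n\,\delta\big).
\end{equation}
In particular $cn\delta^2/(1+\delta)\le Cx^2+Cx\sqrt n\,\delta$, which rules out $\delta\ge1$ when $c_0$ is small. Then \eqref{e:coerc} yields $|R-R_*|+\sqrt n\,\delta\le Cx$. The bound on $z$ follows from $z=R\chi/t$. The remaining claims follow after decreasing $c_0$, using $\|h\|\le\|g\|+\chi$ and \eqref{e:Q}. \bbox

\noindent{\em Proof of Theorem \ref{t:main}, Part 1:} We may assume that $n$ is large. Put $x_0=c_0\sqrt n$ and ${\cal G}_x={\cal E}\cap\{(\hat g,\hat\theta)\in G_x\}$. We have $P(|\hat\chi-\sqrt n|>x)\le Ce^{-cx^2}$. Moreover, the condition $|\chi-\sqrt n|\le x$ confines $s$ to an interval of length at most $Cx\sqrt n$. The bound $\Lambda\le1$ therefore gives
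\begin{equation}\label{e:crude}
P({\cal E}\setminus{\cal G}_{x_0})\le Ce^{-cn}+Cn\Big(\gamma(B_{x_0}^c)+\int_{|Z|>x_0}\varphi(Z)\,dZ\Big)\le Ce^{-cn}.
\end{equation}

We next show that $P({\cal E}^c)\le Ce^{-cn}$. For $0<\epsilon\le1$, consider the penalty $F_\epsilon=F+\frac\epsilon2\|\cdot\|^2$. The corresponding problem \eqref{e:ls} always has a minimiser $\hat w_\epsilon$. A zero residual would force $\hat w_\epsilon$ to be the deterministic minimiser of $F_\epsilon$ and $\varepsilon=X\hat w_\epsilon$, which has probability zero.

The proximal point of $F_\epsilon$ at $(R_*,z_*-\epsilon)$ is again $w_*$. On $B_{x_0}$, the associated values of $\chi_*$ and $Z_*$ change by at most $C$. So Lemma \ref{l:stab} and \eqref{e:crude} hold for $F_\epsilon$ with this reference parameter, uniformly in $\epsilon$. Thus, with probability at least $1-Ce^{-cn}$,
\[
\|\hat w_\epsilon\|\le C\quad\mbox{and}\quad\|\varepsilon-X\hat w_\epsilon\|\ge c\sqrt n .
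\]
By Fatou's lemma, with at least the same probability these bounds hold for infinitely many $\epsilon=1/j$. Any limit point of the corresponding $\hat w_\epsilon$ minimises \eqref{e:ls} and has nonzero residual. This proves the claim.

On $G_{x_0}$ we have $z\ge cn$, so that $\Lambda\le C/\sqrt n$. Hence, for $1\le x\le x_0$ and every Borel set ${\cal B}'\subset\R^{p+1}$,
\[
P((\hat g,\hat Z)\in{\cal B}')\le Cx\int_{{\cal B}'}\gamma(dg)\varphi(Z)\,dZ+Ce^{-cx^2}.
\]
This contains \eqref{e:dom}. Together with Lemma \ref{l:conc}, it also gives
\begin{equation}\label{e:good}
P({\cal G}_x^c)\le Ce^{-cx^2},
\end{equation}
and \eqref{e:rate} follows from Lemma \ref{l:stab}. Finally, $f\circ w_*$ is $\tau_*/\sqrt n$-Lipschitz. Gaussian concentration, \eqref{e:dom} and \eqref{e:rate} then give \eqref{e:lip}. \bbox

\section{Bound to the normal for the effective noise}

We first record that an estimate valid for each deterministic parameter may be used at the random parameter $\hat\theta$.

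\begin{lemma}\label{l:transfer}
Let $Y_\theta(g)$ be jointly measurable. Suppose that $\sup_{\theta\in\Theta_x}\gamma(|Y_\theta|>\epsilon)\to0$ for all fixed $x$ and $\epsilon>0$. Then $Y_{\hat\theta}(\hat g)\to0$ in probability.
\end{lemma}

\pf On $G_x$, the density \eqref{e:master} equals $2QR^{-2}\varphi(Z)\Lambda\le C/\sqrt n$. Also $\theta\in\Theta_{Cx}$, a set of area at most $Cx^2\sqrt n$. By \eqref{e:good},
\[
P(|Y_{\hat\theta}(\hat g)|>\epsilon)\le Cx^2\sup_{\theta\in\Theta_{Cx}}\gamma(|Y_\theta|>\epsilon)+Ce^{-cx^2}.
\]
Let $n\to\infty$ and then $x\to\infty$. \bbox

The number of degrees of freedom $\tr J_\theta$ need not be continuous in $g$ or in $\theta$. We control it through Stein's identity.

\begin{lemma}\label{l:stein}
Under {\rm (B)}, for fixed $x$ and uniformly in $\theta\in\Theta_x$,
\[
E|\Delta_\theta-\Delta_*|=o(\sqrt n)\quad\mbox{and}\quad E|v_\theta-v_*|=o(n).
\]
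\end{lemma}

\pf Let $V=(z/R)w_\theta-(z_*/R_*)w_*$. Then $\nabla V=J_\theta-J_*$ and $\Delta_\theta-\Delta_*={\rm div}\,V-\ip gV$. By \eqref{e:liptheta},
\begin{equation}\label{e:wdiff}
E\|w_\theta-w_*\|^2\le Cx^2/n .
\end{equation}
Since $|z/R-z_*/R_*|\le Cx$, we obtain $E\|V\|^2\le Cx^2$. The first claim follows from \eqref{e:stein2} and (B). The second follows from $|v_\theta-v_*|\le x\sqrt n+\sqrt p\,\|J_\theta-J_*\|_{HS}$. \bbox

\noindent{\em Proof of Theorem \ref{t:main}, Part 2:} Fix $x$ and work on $G_x$. Expand the coefficients in \eqref{e:split} in the indicators that define $L$. This produces monomials of degree at most two, whose coefficients have absolute sum at most $Ct^2(z+\|h\|^2)\le Cn$.

Let $P_z$ be an independent Poisson variable with mean $z$. Then $P_z+K$ has mean $z+\tr J$ and variance $v_\theta\ge cn$. Conditioning on at most two indicators changes each of these by at most two. By \eqref{e:llt}, for each monomial $\mathfrak m$ and each $j\in\{n-1,n\}$,
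\[
E_L[\mathfrak m\,\pi_z(j-K)]=E_L[\mathfrak m]\,\big(\varphi_{v_\theta}(n-z-\tr J)+O(1/n)\big).
\]
Summing, and using $Q\ge z\ge cn$, we get
\[
\Lambda=\varphi_{v_\theta}(n-z-\tr J)+O(1/n).
\]
The definitions \eqref{e:defs} give the identity
\begin{equation}\label{e:id}
n-z-\tr J_\theta=n-s-\Delta_\theta-\frac zRZ .
\end{equation}
Put $\Lambda'=\varphi_{v_*}(n-s-\Delta_*-\sqrt nZ/\tau_*)$. The derivatives of $\varphi_v(y)$ in $y$ and in $v$ are bounded by $C/v$ and $C/v^{3/2}$, respectively. Hence, on $G_x$,
\[
|\Lambda-\Lambda'|\le\frac Cn\big(x^2+|\Delta_\theta-\Delta_*|\big)+\frac C{n^{3/2}}|v_\theta-v_*| .
\]
By Lemmas \ref{l:jac} and \ref{l:stab}, we have $ds\,dZ\le C\,dR\,dz$ there, and $\theta$ lies in the set $\Theta_{Cx}$ of area at most $Cx^2\sqrt n$. Lemma \ref{l:stein} now shows that
\[
\int|\Lambda-\Lambda'|\,\gamma(dg)\,\varphi(Z)\,ds\,dZ\longrightarrow0,
\]
where the integral runs over the image of $G_x$.

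The measure $\Lambda'\gamma(dg)\varphi(Z)\,ds\,dZ$ is a probability measure. It is the law of $(g,s,Z)$ when $(g,Z,N)$ is standard Gaussian and $s$ is defined as in \eqref{e:N}. By \eqref{e:good}, the upper limit of the distance in \eqref{e:tv} is therefore at most $Ce^{-cx^2}$. Letting $x\to\infty$ proves \eqref{e:tv}.

Finally, \eqref{e:df} follows from \eqref{e:id}, \eqref{e:N} and \eqref{e:rate}, because Lemmas \ref{l:transfer} and \ref{l:stein} give $\Delta_{\hat\theta}(\hat g)-\Delta_*(\hat g)=o_P(\sqrt n)$. \bbox

\section{Appendix}

\subsection{Standard estimates}

For a locally Lipschitz $f:\R^p\to\R$ and $q\ge2$, the Gaussian Poincar\'e inequality in $L^q$ \cite{Pi} states that
\begin{equation}\label{e:poinc}
(E|f-Ef|^q)^{1/q}\le C\sqrt q\,(E\|\nabla f\|^q)^{1/q}.
\end{equation}
For a Lipschitz $V:\R^p\to\R^p$, the second order Stein identity (see \cite{BZ21}) states that
\begin{equation}\label{e:stein2}
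E({\rm div}\,V-\ip gV)^2=E\|V\|^2+E\tr[(\nabla V)^2].
\end{equation}
Finally, let $W$ be a sum of independent Bernoulli and Poisson variables, with variance $v\ge1$. On $[-\pi,\pi]$, its characteristic function has modulus at most $e^{-v(1-\cos u)}$. Near zero, its logarithm is $iuEW-vu^2/2+O(v|u|^3)$. Fourier inversion gives the classical bounds
\begin{equation}\label{e:llt}
\sup_j|P(W=j)-\varphi_v(j-EW)|\le C/v,\qquad\max_j\pi_z(j)\le z^{-1/2}.
\end{equation}
The constants in this subsection are absolute.

\subsection{Verification of the assumptions for the Lasso}

The variational argument for (A) and the anti-concentration argument for (B) follow ideas from \cite{CMW}.

\medskip

\noindent{\em Proof of Proposition \ref{p:lasso}:} Put $\beta=\beta_0+\Sigma^{-1/2}w_\theta$, let $S_\theta$ be its support, and let $\nu=R\Sigma^{1/2}h$. Then $|\nu_j|\le\lambda\sqrt n$, with equality for $j\in S_\theta$. For almost every $g$, the support and the signs of $\beta$ are locally constant, and $J_\theta$ is the orthogonal projection onto $\Sigma^{1/2}\R^{S_\theta}$. Thus $v_\theta=z$ and $\tr J_\theta=|S_\theta|$. The law of $(\hat g,\hat\theta)$ on $\cal E$ is absolutely continuous, so the last sentence of the proposition follows.

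\smallskip

\noindent(\underline{Condition (A)}) For $w\in L^2(\gamma;\R^p)$, put $\tau=(1+E\|w\|^2)^{1/2}$. Consider the continuous convex functional
\[
\tfrac12\big(\sqrt n\,\tau-E\ip gw\big)_+^2+EF(w).
\]
Its value at zero is at most $Cn$. On the corresponding sublevel set, $E\|\Sigma^{-1/2}w\|_1\le C\sqrt n$. Truncating the coordinates of $\Sigma^{1/2}g$ at a sufficiently large constant then gives
\[
E\ip gw\le C\sqrt n+\tfrac12\sqrt n\,\tau .
\]
Hence $\tau\le C$ on this set, and a minimiser exists.

At the minimiser, put $R=(\sqrt n\,\tau-E\ip gw)_+$ and $z=\sqrt nR/\tau$. The first order condition is $Rg-zw\in\partial F(w)$ almost everywhere. If $R=0$, then $w$ is the constant minimiser of $F$, which gives $R=\sqrt n\,\tau>0$, a contradiction. Thus $w=w_{R,z}$, and Stein's identity turns the definition of $R$ into $z=n-E\tr J$.

If $E\tr J\le n/2$, then $z\ge n/2$. Otherwise
\[
\lambda^2n^2/2\le E\|\nu\|^2\le CR^2(p+n),
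\]
so that $R\ge c\sqrt n$ and $z\ge cn$. This proves (A).

\smallskip

\noindent(\underline{Condition (B)}) Comparing the ranges of the two projections gives $\|J_\theta-J_*\|_{HS}^2\le|S_\theta\triangle S_*|$. At $\theta_*$, put $\eta=R_*\Sigma^{1/2}g$. The vector $\beta_*$ minimises
\[
\lambda\sqrt n\|\beta\|_1+\tfrac{z_*}2\ip{\beta-\beta_0}{\Sigma(\beta-\beta_0)}-\ip\eta\beta .
\]
Fix $j$ and condition on $(\eta_i)_{i\ne j}$. Then $\eta_j$ is Gaussian, with standard deviation at least $c\sqrt n$. Minimising over the other coordinates leaves $\lambda\sqrt n|\beta_j|+q(\beta_j)-\eta_j\beta_j$, where $q$ is convex and does not depend on $\eta_j$. The function $q(u)-z_*\Sigma_{jj}u^2/2$ is an infimum of affine functions, hence concave. So $q'$ exists and is $Cn$-Lipschitz.

Let $d_j=|\eta_j-q'(0)|-\lambda\sqrt n$. For every $\epsilon>0$, we have $P(|d_j|\le\epsilon\sqrt n)\le C\epsilon$. If $d_j<-\epsilon\sqrt n$, then $\beta_{*,j}=0$ and $|\nu_{*,j}|<(\lambda-\epsilon)\sqrt n$. If $d_j>\epsilon\sqrt n$, then $|\beta_{*,j}|\ge c\epsilon/\sqrt n$. In either case, $j\in S_\theta\triangle S_*$ forces
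\[
n|\beta_j-\beta_{*,j}|^2+n^{-1}|\nu_j-\nu_{*,j}|^2\ge c\epsilon^2 .
\]
By \eqref{e:wdiff}, the sum over $j$ of the left-hand side has expectation at most $Cx^2$ for $\theta\in\Theta_x$. Therefore
\[
\sup_{\theta\in\Theta_x}E|S_\theta\triangle S_*|\le C\epsilon n+Cx^2/\epsilon^2 .
\]
Taking $\epsilon=n^{-1/3}$ proves (B). \bbox

\end{document}
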